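\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\Afp}{\mathbb A_f^p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Kbar}{\overline K}
\newcommand{\kbar}{\overline k}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
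\DeclareMathOperator{\Tate}{Tate}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Higher Chow cycles on cubic fourfolds]{Higher Chow cycles and torsion on cubic fourfolds over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a cubic fourfold with good reduction over a finite extension of~$\QQ_p$, with $p\geq 5$. We prove the non-archimedean Hodge-$\mathcal D$-conjecture for~$X$: with rational coefficients, every codimension~$2$ cycle on the special fibre is the boundary of a higher Chow cycle on~$X$. It follows that the prime-to-$p$ torsion in $\CH^2$ of the variety of lines of~$X$ is finite. If the reduction is not supersingular, we lift each cycle to a second cubic, chosen so that the lifted cycle is trivial on the intersection of the two cubics. If it is supersingular, we use cycles whose boundary lies over a Hassett divisor and compute the boundaries of their Hecke translates on an orthogonal Shimura variety.
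\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $K$ be a finite extension of~$\QQ_p$, and let $X/K$ be the generic fibre of a smooth projective scheme with special fibre~$X_0$. The localisation sequence for higher Chow groups contains boundary maps
\[
\partial\colon \CH^{i+1}(X,1)_\QQ \longrightarrow \CH^i(X_0)_\QQ\, .
\]
A cycle that lifts to~$X$ is always in the image. However, $X_0$ often carries many more cycles than~$X$, and it is much less clear whether these are boundaries. Beilinson's conjectures predict that they are if $X$ is defined over a number field. Following Sreekantan~\cite{Sr}, we refer to the surjectivity of~$\partial$ as the non-archimedean Hodge-$\mathcal D$-conjecture for~$X$. For $i=1$ it governs the finiteness of the prime-to-$p$ torsion in~$\CH^2(X)$.

Surjectivity was proven for products of two elliptic curves by Spie\ss~\cite{Sp}, after work of Mildenhall~\cite{Mild}, and for a class of abelian surfaces by Sreekantan~\cite{Sr}. It does not hold for all varieties over~$K$. Asakura and Saito~\cite{AS} showed that it fails for suitable generic surfaces of degree at least~$5$ in~$\PP^3$, and that these have infinite torsion in~$\CH^2$; see also Rosenschon--Srinivas~\cite{RS}. Over~$\CC$, the analogous conjecture was proven for general K3 and abelian surfaces by Chen and Lewis~\cite{CL}. Higher Chow cycles on complex cubic fourfolds and on their varieties of lines have been constructed by Collino~\cite{Col} and Ma--Sato~\cite{MS}. To our knowledge, the $p$-adic question for cubic fourfolds has remained open. We answer it for $p\geq 5$.

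\begin{theorem}\label{thm:main}
Let $K$ be a finite extension of~$\QQ_p$, with $p\geq 5$. Let $X$ and~$X_0$ be the generic and special fibres of a smooth cubic hypersurface in~$\PP^5$ over the ring of integers of~$K$. Write $F(X)$ and $F(X_0)$ for their varieties of lines.
\begin{enumerate}
\item\label{main1} The boundary maps
\[
\CH^3(X,1)_\QQ\to \CH^2(X_0)_\QQ\qquad\text{and}\qquad \CH^2(F(X),1)_\QQ\to \Pic(F(X_0))_\QQ
\]
are surjective.
\item\label{main2} The prime-to-$p$ torsion subgroup of $\CH^2(F(X))$ is finite. If $T$ is the prime-to-$p$ torsion subgroup of $\CH_1(X)$, then $6T$ is finite.
\end{enumerate}
\end{theorem}

We do not assume that $X$ is defined over a number field. Since the Tate conjecture holds for~$X_0$ (Charles~\cite{Cha}, Madapusi Pera~\cite{MP1}), part~\ref{main1} also implies that the regulator $\CH^3(X,1)\otimes\QQ_\ell\to H^1\bigl(K,H^4(X_{\Kbar},\QQ_\ell(3))\bigr)$ is surjective for all $\ell\neq p$.

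\subsection{}
By a theorem of Markman~\cite{Mar}, a Hodge isometry between the rational primitive cohomology groups of two cubic fourfolds is algebraic. We may therefore replace~$X$ by any cubic in its Hecke orbit. To follow what this does to the special fibre, we use the integral period map and the special endomorphisms of Madapusi Pera. These tools are recalled in Sections \ref{sec:basics} and~\ref{sec:period}.

If $X_0$ is not supersingular, we treat the cycles on~$X_0$ one at a time. As in Madapusi Pera's proof of the Tate conjecture, each cycle is lifted on a lifting~$X'$ of~$X_0$ that depends on the cycle. Our problem concerns the given lifting~$X$, so $X'$ has to be tied to~$X$. If $f$ is an equation for~$X$, we take for~$X'$ a cubic $f+t\lambda^3=0$, with $\lambda$ a linear form. Lifting the cycle imposes one condition on $(t,\lambda)$, and making it trivial on the cubic threefold $f=\lambda=0$ imposes five more. There are six parameters, and any solution exhibits the cycle as a boundary. In Sections \ref{sec:pencil} and~\ref{sec:nonss} we show that solutions exist after a suitable Hecke translation.

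\subsection{}
The prime-to-$p$ Hecke orbit of a supersingular point is finite, so in that case we cannot move~$X_0$ into general position. We use instead that the universal cubic has very small Chow groups. This gives higher Chow cycles with boundary over certain Hassett divisors (Section~\ref{sec:hassett}). If the theorem failed for~$X$, the boundaries of all their Hecke translates would vanish. This would force an identity among the short vectors of every lattice in a certain genus, and in Section~\ref{sec:ss} we write down lattices that contradict it. Section~\ref{sec:proof} completes the proof.

\subsection{}
Our arguments say nothing about $p$-primary torsion, which requires information on the $p$-adic regulator. Nor do we treat cubics with bad reduction, or the primes $2$ and~$3$.

\section{Basics on cubic fourfolds and boundary maps}\label{sec:basics}

\subsection{}
Throughout, $p\geq 5$. We write $\cO$ for the ring of integers of~$K$, $\pi$ for a uniformiser, $k$ for the residue field, and $v$ for the valuation of~$\Kbar$ with $v(\pi)=1$. We fix an embedding $\Kbar\subset\CC$ and a prime $\ell\neq p$ with $\ell\equiv 1 \bmod 3$. Until Section~\ref{sec:proof} we freely replace~$K$ by finite extensions.

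For a smooth cubic fourfold~$X$ with hyperplane class~$h$, let $V(X)$ be the primitive part of its geometric cohomology $H^4(-,\QQ_\ell(2))$. This is a quadratic space of dimension~$22$. If $X/K$ has good reduction we identify $V(X)$ with~$V(X_0)$. Over a finitely generated field, a \emph{Tate class} is a vector fixed by an open subgroup of the Galois group. We write $\Tate(X_0)\subset V(X_0)$ for the space of Tate classes. We call $X_0$ \emph{supersingular} if $\Tate(X_0)=V(X_0)$, or equivalently, if its crystalline cohomology in degree~$4$ has only one slope.

\subsection{}\label{ss:fano}
The variety of lines $F(X)$ is a smooth projective fourfold with $b_1=0$, and in characteristic~$0$ it is hyperk\"ahler of $\mathrm{K3}^{[2]}$-type. Let $\theta$ be its Pl\"ucker class. Let $\alpha$ be the correspondence from $X$ to~$F(X)$ given by the universal line, and put $\beta={}^t\alpha\circ\theta^2$. By~\cite{BD}, $\alpha$ is an isomorphism of $V(X)$ onto the primitive part of $H^2(F(X),\QQ_\ell(1))$, and
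\begin{equation}\label{eq:BD}
\beta\alpha(a)=-6a\, ,\qquad \alpha(a)^2\cdot\theta^2=-6\,a^2\qquad\text{for $a\in V(X)$.}
\end{equation}
In characteristic~$p$ these statements follow by lifting.

Let $Y\subset X$ be a smooth hyperplane section. Then $F(Y)$ is a smooth, geometrically connected surface with $h^1(\cO_{F(Y)})=5$, in any characteristic; see~\cite{AK}. The universal line gives a map $\alpha_Y\colon\CH^2(Y)\to\Pic(F(Y))$, and $\alpha_Y(Z|_Y)=\alpha(Z)|_{F(Y)}$ for $Z\in\CH^2(X)$. In characteristic~$0$, the map $\alpha_Y\otimes\QQ$ is injective on cycles of degree~$0$; see \cite{CG} and~\cite{Mur}.

\subsection{}
Let $X/K$ be a smooth cubic fourfold such that inertia acts on~$V(X)$ through a finite group. We do not require good reduction here. If $K'/K$ is a finite extension whose inertia group~$I'$ acts trivially, the $\ell$-adic regulator gives
\[
\rho\colon \CH^3(X_{K'},1)\to H^1\bigl(K',V(X)(1)\bigr)\to H^1\bigl(I',V(X)(1)\bigr)=V(X)\, .
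\]
Let $B(X)\subset V(X)$ be the $\QQ_\ell$-span of the images of these maps for all such~$K'$. If $X$ has good reduction, then $\rho(\xi)$ is, up to sign, the primitive part of the cohomology class of~$\partial\xi$. Most of the paper is devoted to the following statement.

\begin{theorem}\label{thm:B}
If $X$ has good reduction, then $\Tate(X_0)\subset B(X)$.
\end{theorem}

\begin{lemma}\label{lem:isog}
Let $X$ and~$X'$ be two cubics for which $B$ is defined. Every Hodge isometry $H^4_{\mathrm{prim}}(X_\CC,\QQ)\to H^4_{\mathrm{prim}}(X'_\CC,\QQ)$ maps $B(X)$ onto~$B(X')$.
\end{lemma}

\begin{proof}
Transport the isometry by~$\alpha$ and extend it by $\theta\mapsto\theta'$. This gives a Hodge isometry $H^2(F(X_\CC),\QQ)\to H^2(F(X'_\CC),\QQ)$ for the Beauville--Bogomolov forms. Markman~\cite{Mar} proves that every such isometry between projective varieties of $\mathrm{K3}^{[n]}$-type is induced by an algebraic correspondence. By~\eqref{eq:BD}, the original isometry and its inverse are then algebraic too. The correspondences can be defined over a finite extension of~$K$, and their action on higher Chow groups commutes with~$\rho$.
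\end{proof}

\section{The period map and special endomorphisms}\label{sec:period}

\subsection{}
Let $\Lambda$ be the primitive cohomology lattice of a complex cubic fourfold. It is even of signature $(20,2)$. The group $\Lambda^\vee/\Lambda$ has order~$3$ and has a distinguished generator~$\mu$, with $\mu^2\equiv 2/3 \bmod 2$. Let $D$ be a component of the period domain, and let $\Gamma\subset\SO(\Lambda)$ be the subgroup that preserves $D$ and~$\mu$.

For $d\equiv 2\bmod 6$, the Hassett divisor $\cC_d\subset\Gamma\backslash D$ is the image of the hyperplanes~$m^\perp$, where $m\in\mu+\Lambda$ is primitive in~$\Lambda^\vee$ and $m^2=d/3$. The divisor~$\cC_6$ is defined in the same way by the roots of~$\Lambda$, that is, the vectors of norm~$2$. In each case the vectors in question form a single $\Gamma$-orbit, by Eichler's criterion; see~\cite{Has}.

Let $\cS(\Lambda)$ be the integral canonical model over~$\cO$ of the stack $[\Gamma\backslash D]$. Put $G=\mathrm{GSpin}(\Lambda_\QQ)$, and let $\cS_\infty$ be the tower of integral canonical models for~$G$ with hyperspecial level at~$p$; see~\cite{MP2}. We fix a scheme~$\cS$ of neat level in this tower that is finite \'etale over~$\cS(\Lambda)$. It is smooth over~$\cO$ and carries the Kuga--Satake abelian scheme. We denote by~$\VV$ the $\QQ_\ell$-local system associated with~$\Lambda$.

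At a geometric point~$x$ of~$\cS_\infty$, the level structure gives an isometry~$\eta_x$ from the prime-to-$p$ adelic version of~$\VV_x$ to $\Lambda\otimes\Afp$. For $g\in G(\Afp)$, the Kuga--Satake varieties at $x$ and~$xg$ are related by a prime-to-$p$ quasi-isogeny. This identifies $\VV_{xg}$ with~$\VV_x$, in such a way that $\eta_{xg}=g^{-1}\eta_x$. At complex points the identification comes from a rational Hodge isometry. Recall also that $G(\Afp)\to\SO(\Lambda\otimes\Afp)$ is surjective.

Let $U\subset\mathbb A^{56}_\cO$ be the space of smooth cubic forms. Let $\widetilde U\to U$ be the \'etale double cover that orients the primitive cohomology.

\begin{theorem}\label{thm:period}
There is a period morphism $\iota\colon\widetilde U\to\cS(\Lambda)$ with the following properties.
\begin{enumerate}
\item\label{per1} It is smooth, and $\iota^*\VV$ is isometric to the local system with fibres~$V(X)$, compatibly with Hodge structures at complex points.
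\item\label{per2} Over~$\CC$ it is a principal bundle under $\mathrm{GL}_6/\mu_3$ over the complement of $\cC_2\cup\cC_6$.
\item\label{per3} The sheaf~$\VV$ has no nonzero section over a non-empty open subset of~$\cS_{\kbar}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part~\ref{per1} is due to Madapusi Pera; see the last section of~\cite{MP1}. The descent of the period map and the integral comparison that gives smoothness are written out in detail by Fu and Moonen \cite[Sections 6--7]{FM}, in the parallel case of Gushel--Mukai sixfolds. (They point out that the isometry may need a quadratic extension of the base field, which is harmless here.) Part~\ref{per2} combines Voisin's Torelli theorem~\cite{Vo} with the theorem of Laza~\cite{La} and Looijenga~\cite{Lo}.

The stack $\cS(\Lambda)_{\kbar}$ is connected by~\cite{MP3}, so the image of~$\iota$ is dense in it. By \cite[4.4.1]{De}, the geometric monodromy group of the universal cubic over~$\kbar$ is finite or open in the orthogonal group. It is not finite, as not all cubics are supersingular. This gives~\ref{per3}.
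\end{proof}

For a cubic with good reduction we choose a point $x\in\cS_\infty(\cO_{\Kbar})$ above its period point, and we write $x_0\in\cS_\infty(\kbar)$ for the reduction of~$x$.

\subsection{}
Let $L(x_0)$ be the $\ZZ_{(p)}$-module of special endomorphisms of the Kuga--Satake variety at~$x_0$, taken up to prime-to-$p$ isogeny. It is a positive definite quadratic module. We have $L(x_0g)=L(x_0)$, and $\eta_{x_0}$ embeds $L(x_0)$ isometrically in $\Lambda\otimes\Afp$. We use the same letter for a special endomorphism and for its realisations. Let $H$ be the crystalline realisation of~$\Lambda$ at~$x_0$. It is a self-dual $W(\kbar)$-lattice, with Hodge slopes $-1,0,1$ of multiplicities $1,20,1$.

\begin{theorem}[Madapusi Pera {\cite[Theorem~6.4]{MP1}, \cite[Section~5]{MP2}}]\label{thm:special}
Suppose $x_0$ is a $G(\Afp)$-translate of a point that comes from a cubic over~$\kbar$.
\begin{enumerate}
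\item\label{sp1} The space $L(x_0)\otimes\QQ_\ell$ is the space of Tate classes in~$\VV_{x_0}$, and $L(x_0)\otimes\ZZ_p$ is a saturated submodule of the Frobenius invariants of~$H$.
\item\label{sp2} For $0\neq m\in L(x_0)$, the locus in the formal neighbourhood of~$x_0$ to which $m$ deforms is flat over~$\cO$ and is defined by one equation~$\varphi_m$. It is formally smooth if the image of~$m$ in $\mathrm{gr}^0(H/pH)$ is nonzero.
\end{enumerate}
\end{theorem}

The hypothesis on~$x_0$ guarantees the independence of~$\ell$ that is assumed in~\cite{MP1}.

\begin{lemma}\label{lem:smooth}
Suppose $x_0$ comes from a cubic that is not supersingular, and let $m\in L(x_0)\smallsetminus pL(x_0)$. Then the divisor $\varphi_m=0$ is formally smooth over~$\cO$.
\end{lemma}

\begin{proof}
The break points of the Newton polygon of~$H$ lie on the Hodge polygon. By the Newton--Hodge decomposition~\cite{Ka}, the part~$H_0$ of slope~$0$ is an orthogonal direct summand of~$H$, and it is generated by its Frobenius invariants. Hence $H_0/pH_0$ is a nondegenerate subspace of $\Fil^0(H/pH)$. As $\Fil^1$ is orthogonal to~$\Fil^0$, this subspace injects into~$\mathrm{gr}^0$. By Theorem~\ref{thm:special}\ref{sp1}, the image of~$m$ in $H_0/pH_0$ is nonzero.
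\end{proof}

\section{Lifting cycles along a pencil of cubics}\label{sec:pencil}

\subsection{}
Let $\cX\subset\PP^5_\cO$ be a smooth cubic with equation~$f$, and let $i\colon X_0\to\cX$ be the inclusion. By the localisation sequence, a class~$Z_0$ on~$X_0$ is a boundary if and only if $i_*Z_0=0$.

\begin{lemma}\label{lem:pencil}
Let $\lambda$ be a linear form such that $\cY=\cX\cap\{\lambda=0\}$ is a smooth cubic threefold over~$\cO$. Let $t\in\pi\cO$, and let $\cX'$ be the cubic $f+t\lambda^3=0$. Suppose $\cZ\in\CH^2(\cX')_\QQ$ has degree~$0$ on the fibres and restricts to zero on the generic fibre of~$\cY$. Then its special fibre $Z_0\in\CH^2(X_0)_\QQ$ is the boundary of a class in $\CH^3(X,1)_\QQ$.
\end{lemma}

\begin{proof}
If $t=0$ then $i_*Z_0=\operatorname{div}(\pi)\cdot\cZ=0$. Assume $t\neq 0$. The push-forward of~$\cZ$ to $\CH^3(\PP^5_\cO)_\QQ=\QQ h^3$ is zero, because $\cZ$ has degree~$0$. Intersect this push-forward with the Cartier divisor~$\cX$. On~$\cX'$ we have $f=-t\lambda^3$, so $\cX$ restricts to the divisor $v(t)X_0+3\cY$. Writing $j\colon\cY\to\cX$ for the inclusion, we obtain
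\[
v(t)\, i_*Z_0+3\,j_*(\cZ|_\cY)=0\qquad\text{in $\CH^3(\cX)_\QQ$.}
\]
By assumption $\cZ|_\cY$ is pushed forward from $\Pic(Y_0)_\QQ=\QQ h$. Since $h$ extends to~$\cY$, this push-forward is zero. Hence $i_*Z_0=0$.
\end{proof}

\subsection{}
We will find $t$ and~$\lambda$ by a dimension count. This requires a finiteness statement on the special fibre.

\begin{definition}
A smooth cubic fourfold over an algebraically closed field is \emph{without defect} if its primitive cohomology restricts to zero in $H^4(Y,\QQ_\ell(2))$ for every hyperplane section~$Y$, singular or not.
\end{definition}

\begin{lemma}\label{lem:finite}
Let $X_0/\kbar$ be without defect. Let $\cL_0$ be a line bundle on~$F(X_0)$ with class~$\alpha(a)$, where $a\in V(X_0)$ and $a^2\neq 0$. Then $\cL_0$ is numerically trivial on $F(Y)$ for every hyperplane section~$Y$. There are only finitely many smooth~$Y$ for which $\cL_0|_{F(Y)}$ is trivial.
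\end{lemma}

\begin{proof}
The degree of~$\cL_0$ on a curve $C\subset F(Y)$ is the intersection number of~$a$ with the $2$-cycle swept out by the lines in~$C$. That cycle lies on~$Y$, so the degree is~$0$.

The smooth~$Y$ with $\cL_0|_{F(Y)}$ trivial form a locally closed subset of the dual projective space. Suppose this subset contains a curve. Let $C$ be the smooth complete model of that curve, and let $e>0$ be the degree of~$\cO_C(1)$. The scheme
\[
W=\{(l,c)\in F(X_0)\times C \mid l\subset Y_c\}
\]
is the zero scheme of a section of $\mathcal U^\vee\boxtimes\cO_C(1)$, where $\mathcal U$ is the tautological bundle of rank~$2$. The localised top Chern class $\omega\in\CH_3(W)$ pushes forward to $e\theta$ on~$F(X_0)$. By~\eqref{eq:BD},
\[
\deg\bigl(\theta\cdot c_1(\cL_0)^2\cap\omega\bigr)=-6e\,a^2\neq 0\, .
\]
On the other hand, the pullback of~$\cL_0$ to~$W$ is trivial over a dense open subset of~$C$. So $c_1(\cL_0)\cap\omega$ is supported on finitely many fibres~$F(Y_c)$. As $\cL_0$ is numerically trivial on each of these, the degree above is~$0$. This is a contradiction.
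\end{proof}

\begin{proposition}\label{prop:nodefect}
Suppose $X_0$ is not supersingular and $X_{0,\kbar}$ is without defect. Then $\Tate(X_0)\subset B(X)$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:special}\ref{sp1} it suffices to show that $B(X)$ contains every $m\in L(x_0)\smallsetminus pL(x_0)$. After scaling~$m$ and enlarging~$K$, we may assume that $m$ is a true endomorphism defined over~$k$.

By Lemma~\ref{lem:smooth} and the smoothness of~$\iota$, the pullback of~$\varphi_m$ defines a formally smooth divisor in the formal neighbourhood of $f\bmod\pi$ in~$U$. Its differential is a nonzero linear functional on the space of cubic forms over~$k$. As $p\geq 5$, cubes of linear forms span that space. After enlarging~$K$ and changing coordinates, we may therefore assume that the differential is nonzero on~$z_5^3$, and that the hyperplane section $Y_0=X_0\cap\{z_5=0\}$ is smooth. Put
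\[
R=\cO[\![u_0,\ldots,u_4]\!]\, ,\qquad \lambda_u=z_5+u_0z_0+\cdots+u_4z_4\, .
\]
By the implicit function theorem, there is a unique~$\tau$ in the maximal ideal of~$R$ with $\varphi_m(f+\tau\lambda_u^3)=0$. Modulo~$\pi$ the solution is $\tau=0$, so $\tau\in\pi R$. Let $\cX'_R$ be the cubic $f+\tau\lambda_u^3=0$, and let $\cY_R\subset\cX'_R$ be the smooth threefold $f=\lambda_u=0$.

The endomorphism~$m$ lifts to the Kuga--Satake abelian scheme of~$\cX'_R$. For a complex embedding of the fraction field of~$R$ it therefore defines a Hodge class. By the Lefschetz $(1,1)$-theorem, a nonzero multiple of~$\alpha(m)$ is the class of a line bundle on the geometric generic fibre of~$F(\cX'_R)$. This class is Galois invariant and $F(\cX'_R)$ is regular. Hence there is a line bundle~$\cL$ on $F(\cX'_R)$ with class $n\alpha(m)$, for some integer $n\neq 0$.

Let $\cL_0$ be the restriction of~$\cL$ to~$F(X_0)$. Since $m^2>0$, Lemma~\ref{lem:finite} applies. The restriction of~$\cL_0$ to~$F(Y_0)$ is numerically trivial, and so it is torsion, because $k$ is finite. Replacing~$\cL$ by a power, we may assume it is trivial.

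Now $\cL$ defines a section of the Picard scheme of $F(\cY_R)$ over~$R$. Let $I\subset R$ be the ideal of the locus where this section is zero. Near the origin of the closed fibre, the ideal of the zero section is generated by $h^1(\cO_{F(Y_0)})=5$ elements. Since $\dim R=6$, we get
\[
\dim R/I\geq 1\, .
\]
Modulo~$\pi$ the family $F(\cX'_R)$ is constant, and $\cL$ is the pullback of~$\cL_0$; here we use that $R/\pi$ is reduced and $b_1(F(X_0))=0$. The finiteness assertion of Lemma~\ref{lem:finite} thus gives $\dim R/(I,\pi)=0$. It follows that $R/I$ is finite over~$\cO$ and has a point with values in the ring of integers of a finite extension of~$K$. We enlarge~$K$ and specialise to this point.

We obtain $\cX'$ and~$\cY$ as in Lemma~\ref{lem:pencil}, together with a line bundle~$\cL$ on~$F(\cX')$ that is trivial on~$F(\cY)$. Put $\cZ=\beta(c_1(\cL))$. By~\eqref{eq:BD} its class is $-6nm$, so it has degree~$0$, and $\alpha(\cZ)=-6c_1(\cL)$ in $\Pic(F(X'))_\QQ$. By Section~\ref{ss:fano}, the restriction of~$\cZ$ to the generic fibre of~$\cY$ is zero. Lemma~\ref{lem:pencil} now gives $m\in B(X)$.
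\end{proof}

\section{The non-supersingular case}\label{sec:nonss}

\subsection{}
Assume $X_0$ is not supersingular. Let $Z\subset\cS_k$ be the closure of the image of the orbit $x_0G(\Afp)$. Let $Z_1$ be an irreducible component of~$Z$ through the image of~$x_0$, and let $\zeta$ be its generic point. The next lemma is an elementary instance of Chai's principle that Hecke-stable subvarieties have large monodromy~\cite{Chai}.

\begin{lemma}\label{lem:notate}
There are no nonzero Tate classes in the fibre of~$\VV$ at~$\zeta$.
\end{lemma}

\begin{proof}
Choose a geometric point~$y$ of~$\cS_\infty$ above~$\zeta$, and use~$\eta_y$ to view the space of Tate classes as a subspace $T\subset\Lambda\otimes\QQ_\ell$. Tate classes specialise to Tate classes at~$x_0$, so $T$ is a proper subspace. It is nondegenerate, because the Galois representation is semisimple by the theorems of Tate and Zarhin~\cite{Za} for the Kuga--Satake variety.

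Put $\Lambda_\ell=\Lambda\otimes\ZZ_\ell$. The prime-to-$p$ Hecke correspondences are finite \'etale and preserve~$Z$. So for $g\in G(\QQ_\ell)$, the point~$yg$ lies above one of the finitely many generic points of~$Z$. The lattice of integral Tate classes at that point is $T\cap g\Lambda_\ell$. Hence the discriminants of these lattices have bounded valuation.

Suppose $T\neq 0$. One of $T$ and~$T^\perp$ has dimension between $1$ and~$11$; call it~$T'$. Since $\ell\equiv1\bmod 3$, the lattice $\Lambda_\ell$ is a sum of eleven hyperbolic planes. Every integral lattice in~$T'$ therefore embeds primitively in~$\Lambda_\ell$, and by Witt's theorem it has the form $T'\cap g\Lambda_\ell$. The discriminants of $T\cap g\Lambda_\ell$ and $T^\perp\cap g\Lambda_\ell$ have the same valuation, because $\Lambda_\ell$ is unimodular. So that valuation is unbounded, which is a contradiction.
\end{proof}

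\begin{lemma}\label{lem:defect}
A smooth cubic fourfold over a finitely generated extension of~$k$ that has no nonzero primitive Tate classes is geometrically without defect.
\end{lemma}

\begin{proof}
Let $Y$ be a hyperplane section over the algebraic closure. Its singularities are isolated, so a general hyperplane section $S\subset Y$ is a smooth cubic surface in the smooth locus of~$Y$. The threefold $Y\smallsetminus S$ is affine, and hence the Gysin map $H^2(S,\QQ_\ell(1))\to H^4(Y,\QQ_\ell(2))$ is surjective. Thus an open subgroup of the Galois group acts trivially on $H^4(Y,\QQ_\ell(2))$. A nonzero restriction map to this space would give, by duality, a nonzero primitive Tate class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B} if $X_0$ is not supersingular]
Consider the smooth morphism $\widetilde U\times_{\cS(\Lambda)}\cS\to\cS$ on special fibres. Its image is open and contains the image of~$x_0$, so it contains~$\zeta$. By proper base change, the cubics that have defect form a constructible subset of the source. The image of this subset is constructible, and by Lemmas \ref{lem:notate} and~\ref{lem:defect} it does not contain~$\zeta$. Hence all points of a dense open subset of~$Z_1$ come from cubics without defect.

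Choose $g\in G(\Afp)$ such that $x_0g$ maps into this open subset. By smoothness, $xg$ comes from a cubic~$X'$ with good reduction whose special fibre is without defect. That fibre is not supersingular, as it has the same Tate classes as~$X_0$. Proposition~\ref{prop:nodefect} gives the theorem for~$X'$, and Lemma~\ref{lem:isog} transfers it to~$X$.
\end{proof}

\section{Cycles with boundary over a Hassett divisor}\label{sec:hassett}

\subsection{}
Fix $d\geq 8$ with $d\equiv 2\bmod 6$ and $p^2\nmid d$. Let $U_d\subset U_K$ be the divisor of cubics with period in~$\cC_d$, and put $U^\circ=U_K\smallsetminus U_d$.

On the geometric generic fibre over~$U_d$, the primitive Hodge classes form a line. This line contains a unique vector~$m$ of norm~$d/3$ in the coset~$\mu$; the sign is fixed because $\mu\neq-\mu$. Thus $m$ is Galois invariant, and it is algebraic by Zucker's theorem~\cite{Zu}. Spreading out a cycle with class~$m$ gives a $\QQ$-cycle~$\cZ_d$ of codimension~$3$ on the universal cubic over~$U_K$, supported over~$U_d$. Its cohomological counterpart is a special cycle with local coefficients in the sense of Funke and Millson~\cite{FuM}.

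The universal cubic is open in a vector bundle over~$\PP^5$, so its group $\CH^3_\QQ$ is spanned by~$h^3$. This class is nonzero on the generic fibre. Hence $\cZ_d$ is rationally trivial, and there is a class
\[
\xi_d\in\CH^3(\cX_{U^\circ},1)_\QQ
\]
with boundary~$\cZ_d$. Its regulator gives a class in $H^1(U^\circ,\VV(1))$, where we also write $\VV$ for the primitive cohomology sheaf. The residue of this class along~$U_d$ is~$m$.

Let $S^\circ$ be the complement of $\cC_2\cup\cC_6\cup\cC_d$ in~$\cS(\Lambda)_K$.

\begin{lemma}\label{lem:descend}
The pullback of this class to~$\widetilde U$ comes from a unique class $[\xi_d]\in H^1(S^\circ,\VV(1))$. There is a constant $c_d\in\QQ_\ell$ such that the residue of~$[\xi_d]$ along a hyperplane~$m^\perp$ is
\[
m\ \text{ for $\cC_d$},\qquad -c_d\,m\ \text{ for $\cC_2$},\qquad 0\ \text{ for $\cC_6$}.
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:period}\ref{per2}, over~$S^\circ_{\Kbar}$ the map~$\iota$ is a principal bundle under a connected group. So the sheaves $R^j\iota_*\QQ_\ell$ are constant. Since $H^0(S^\circ_{\Kbar},\VV)=0$, the Leray spectral sequence shows that $\iota^*$ is an isomorphism on geometric~$H^1$ with coefficients in~$\VV(1)$. For the same reason, $H^1$ over~$K$ is on both sides the space of Galois invariants in geometric~$H^1$. This proves the first assertion. It also gives the residue along~$\cC_d$, because $\iota$ is smooth.

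The residue along~$m^\perp$ is a vector in $\Lambda\otimes\QQ_\ell$, and it depends $\Gamma$-equivariantly on the hyperplane. The stabiliser of~$m$ has no nonzero invariants orthogonal to~$m$, so the residue is a multiple of~$m$. For~$\cC_2$ the factor is the same for all~$m$, as these form one orbit. For~$\cC_6$, the product of the reflections in~$m$ and in a root orthogonal to~$m$ lies in~$\Gamma$. It preserves~$m^\perp$ and sends $m$ to~$-m$, so the residue is~$0$.
\end{proof}

\subsection{}
Let $x\in\cS_\infty(\cO_{\Kbar})$ have reduction~$x_0$ as in Theorem~\ref{thm:special}. For $0\neq m\in L(x_0)$ define
\[
w(m)=v\bigl(\varphi_m(x)\bigr)\in\QQ_{>0}\cup\{\infty\}\, .
\]
This number measures how far $m$ deforms along~$x$, and it does not change if we replace $x$ by~$xg$. For $e\in\{2,d\}$, let $P_e(x_0)$ be the finite set of $m\in L(x_0)$ of norm~$e/3$ such that $\eta_{x_0}(m)$ lies in $\mu+\Lambda\otimes\hat\ZZ^p$ and is not divisible in $\Lambda^\vee\otimes\hat\ZZ^p$ by any prime different from~$p$.

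\begin{proposition}\label{prop:relation}
Suppose the generic point of~$x$ maps to~$S^\circ$, and let $X'/\Kbar$ be a cubic with this period. Then
\[
\sum_{m\in P_d(x_0)}w(m)\,m\;-\;c_d\sum_{m\in P_2(x_0)}w(m)\,m\ \in\ B(X')\, .
\]
\end{proposition}

Note that $X'$ need not have good reduction. The space $B(X')$ is still defined, because $\VV$ is lisse on~$\cS$.

\begin{proof}
Let $\hat R$ be the completed strict local ring of~$\cS$ at~$x_0$. It is regular, and $\VV$ is constant on $\Spec(\hat R)$. The special divisors are finite and unramified over~$\cS$, with smooth generic fibres; see \cite[Section~2]{AGHM}. On $\Spec(\hat R[1/p])$, the divisor~$\cC_e$ is therefore the reduced divisor defined by the product of the~$\varphi_m$ for $m\in P_e(x_0)$. The residue of~$[\xi_d]$ along $\varphi_m=0$ is the one given in Lemma~\ref{lem:descend}.

For $0\neq a\in\hat R$, Kummer theory shows that a class in $H^1(\hat R[1/a],\QQ_\ell(1))$ is determined by its residues along the prime factors of~$a$. The residue of~$[\xi_d]$ along~$\cC_6$ is zero. Its residue along the special fibre of~$\cS$ is a section of~$\VV$ over a dense open subset of that fibre, so it is zero by Theorem~\ref{thm:period}\ref{per3}. The $\varphi_m$ are prime to~$\pi$ by Theorem~\ref{thm:special}\ref{sp2}. Writing $(\varphi_m)$ for the Kummer class, we conclude that $[\xi_d]$ restricts to
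\[
\sum_{m\in P_d(x_0)}(\varphi_m)\otimes m\;-\;c_d\sum_{m\in P_2(x_0)}(\varphi_m)\otimes m\, .
\]
Pulling back along~$x$ shows that the vector in the statement is a nonzero multiple of $\rho(\xi_d|_{X'})$.
\end{proof}

\section{The supersingular case}\label{sec:ss}

\subsection{}
Let $X$ have good supersingular reduction. Then $L=L(x_0)$ has rank~$22$ and $V(X)=L\otimes\QQ_\ell$. Put $L_p=L\otimes\ZZ_p$. This is the Tate module of a supersingular K3 crystal, so $pL_p^\vee\subset L_p$ by Ogus \cite[Section~3]{Og}. The space $L_\QQ$ is positive definite and is isometric to~$\Lambda_\QQ$ at all primes other than~$p$. Its determinant is therefore $3$ modulo squares, and
\[
L_p^\vee/L_p\cong(\ZZ/p\ZZ)^{2\sigma}\qquad\text{with $\sigma\leq 11$.}
\]

By the Serre--Tate theorem, $w(m)$ is the largest~$r$ such that $m$ lifts to an endomorphism of the $p$-divisible group at~$x$ modulo the ideal $\{v\geq r\}$. This definition makes sense for all $m\in L_p$. We put $w(m)=0$ for $m\in L_p[1/p]\smallsetminus L_p$.

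\begin{lemma}\label{lem:w}
The function~$w$ is positive on~$L_p$, invariant under~$\ZZ_p^*$, and locally constant where it is finite. If $m\neq 0$ and $\cG\subset\SO(L_p[1/p])$ is a compact open subgroup, then $\gamma\mapsto w(\gamma m)$ is integrable on~$\cG$.
\end{lemma}

\begin{proof}
The $p$-divisible group at~$x$ is defined over a discrete valuation ring~$\cO'$ with residue field~$\kbar$. By rigidity of quasi-isogenies, the sets $\{w\geq r\}$ with $0<r<\infty$ are open $\ZZ_p$-submodules of~$L_p$. This gives the first three assertions.

Let $E$ be the value at~$\cO'$ of the Dieudonn\'e crystal, with Hodge filtration $\Fil^1\subset E$. The action of $L_p$ on~$E[1/p]$ gives a linear map
\[
\delta\colon L_p\to\Hom(\Fil^1,E/\Fil^1)[1/p]\, .
\]
It is nonzero, because $L_p$ spans the de Rham realisation of~$\Lambda$, which is not equal to its~$\Fil^0$. By Grothendieck--Messing theory, an endomorphism that lifts modulo~$p$ lifts modulo a smaller ideal if and only if $\delta(m)$ vanishes modulo that ideal. Hence there are a nonzero linear form $\psi\colon L_p[1/p]\to\QQ_p$ and a constant~$C$ with
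\[
w(m)\leq C+|v(\psi(m))|\, .
\]
The analytic function $\gamma\mapsto\psi(\gamma m)$ does not vanish on any non-empty open subset of~$\cG$, so its valuation is integrable.
\end{proof}

\subsection{}
We call a lattice~$N$ \emph{admissible} if it satisfies the following conditions:
\begin{itemize}
\item $N$ is even and positive definite of rank~$22$, with determinant~$3p^{2j}$ for some~$j$;
\item the $3$-part of $N^\vee/N$ has a generator~$\nu$ with $\nu^2\equiv 2/3\bmod 2$;
\item $N_p=N\otimes\ZZ_p$ contains a sublattice isometric to~$L_p$.
\end{itemize}
The first two conditions imply that $(N,\nu)$ and $(\Lambda,\mu)$ are isometric over~$\ZZ_q$ for all primes $q\neq p$. By Hilbert reciprocity and the Hasse--Minkowski theorem, they also imply $N_\QQ\cong L_\QQ$. If $N$ is admissible, weak approximation lets us fix an embedding $N\subset L_\QQ$ with $L_p\subset N_p$. We write $P_e(N)$ for the set of vectors of norm~$e/3$ in $\nu+N$ that are primitive in $N+\ZZ\nu$.

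The next proof uses that the self-isogenies of~$x_0$ act irreducibly on~$L_\QQ$. This idea comes from the work of Kisin~\cite{Ki} and Madapusi Pera~\cite{MP1} on Tate's theorem.

\begin{proposition}\label{prop:identity}
Suppose $B(X)\neq V(X)$. Let $N$ be admissible, and let $d$ be as in Section~\ref{sec:hassett}. Then for almost all $\gamma\in\cG=\SO(N_p)$,
\begin{equation}\label{eq:identity}
\sum_{m\in P_d(N)}w(\gamma m)\,m=c_d\sum_{m\in P_2(N)}w(\gamma m)\,m\, .
\end{equation}
\end{proposition}

\begin{proof}
Consider the functions $\gamma\mapsto w(\gamma m)$, for the finitely many nonzero $m\in N+\ZZ\nu$ of norm at most~$d/3$. By Lemma~\ref{lem:w}, almost every element of~$\cG$ has an open neighbourhood~$\Omega$ on which all these functions are finite and constant. On~$\Omega$, the difference of the two sides of~\eqref{eq:identity} is a constant vector $a\in V(X)$.

Let $\gamma\in\Omega\cap\SO(L_\QQ)$. Choose $g\in G(\Afp)$ that carries $(\Lambda,\mu)\otimes\hat\ZZ^p$ to the image of $(\gamma N,\gamma\nu)\otimes\hat\ZZ^p$ under~$\eta_{x_0}$. (A reflection in a root of~$\Lambda$ can be used to correct the determinant.) Since $L_p\subset N_p=\gamma N_p$, we have
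\[
P_e(x_0g)=\gamma P_e(N)\cap L_p\qquad\text{for $e\in\{2,d\}$.}
\]
The generic point of~$xg$ maps to~$S^\circ$. Otherwise one of the vectors~$\gamma m$ considered above would lift along~$x$, and then $w(\gamma m)$ would be infinite. Since $w$ vanishes outside~$L_p$, Proposition~\ref{prop:relation} and Lemma~\ref{lem:isog} give $\gamma a\in B(X)$.

By weak approximation, $\Omega\cap\SO(L_\QQ)$ is Zariski dense in the special orthogonal group. So the entire $\SO(V(X))$-orbit of~$a$ lies in the proper subspace~$B(X)$. The representation is irreducible, and hence $a=0$.
\end{proof}

\subsection{}\label{ss:lattices}
We now construct the lattices that will be used if $\sigma\leq 10$. Let $M$ be an even positive definite lattice of rank~$21$ with discriminant group $\ZZ/2\ZZ\oplus(\ZZ/p\ZZ)^2$. Assume that the element~$\kappa$ of order~$2$ satisfies $\kappa^2\equiv 1/2\bmod 2$, and that $\kappa+M$ contains no vector of norm~$1/2$. Let $r(M)$ be the number of roots of~$M$, and let $s(M)$ be the number of vectors of norm~$5/2$ in $\kappa+M$.

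With $\epsilon$ a vector of norm~$6$, put
\[
N(M)=(\ZZ\epsilon\perp M)+\ZZ\,(\epsilon/2+\kappa)\, ,\qquad \nu=\epsilon/3\, .
\]
This lattice is even of determinant~$3p^2$. It is maximal at~$p$: an overlattice of index~$p$ would have signature~$22$ and the discriminant form of~$A_2$, which Milgram's formula excludes. All maximal lattices in a quadratic space over~$\QQ_p$ are isometric, so $N(M)$ is admissible.

The vectors in $\nu+N(M)$ are of the form $a\epsilon+y$, with either $a\in\frac13+\ZZ$ and $y\in M$, or $a\in-\frac16+\ZZ$ and $y\in\kappa+M$. The vector $-2\epsilon/3$ has norm~$8/3$ but is not primitive. Hence
\begin{equation}\label{eq:P}
\begin{aligned}
P_2(N(M))&=\{\epsilon/3\}\, ,\\
P_8(N(M))&=\{\epsilon/3+y\mid y\in M,\ y^2=2\}\\
&\qquad\cup\{-\epsilon/6+y\mid y\in\kappa+M,\ y^2=5/2\}\, .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:two}
There are two such lattices $M_1$ and~$M_2$ with
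\[
2r(M_1)-s(M_1)\neq 2r(M_2)-s(M_2)\, .
\]
\end{lemma}

\begin{proof}
The group $D_{10}^\vee/D_{10}$ has three nonzero classes. The two spinor classes $\mathsf s$ and~$\mathsf c$ each have $512$ shortest vectors, of norm~$5/2$. The class~$\mathsf v$ has $20$ shortest vectors, of norm~$1$. The nonzero class~$\mathsf e$ of $E_7^\vee/E_7$ has $56$ shortest vectors, of norm~$3/2$.

Let $M_1$ be obtained from $D_{10}\perp E_7\perp Q$ by adjoining $(\mathsf s,\mathsf e)$. Here $Q$ is the even lattice of rank~$4$ given by a maximal order in the quaternion algebra ramified at $p$ and~$\infty$. Its discriminant group is $(\ZZ/p\ZZ)^2$, and it has at most $24$ roots. The coset $\kappa+M_1$ is the union of the classes $(\mathsf c,0)$ and $(\mathsf v,\mathsf e)$. Thus $r(M_1)\leq 180+126+24$ and $s(M_1)=512+20\cdot 56$, which gives
\[
2r(M_1)-s(M_1)\leq-972\, .
\]

If $p\equiv1\bmod4$, there is an even positive definite lattice~$Q'$ of rank~$20$ and determinant~$p$; see \cite[Corollary~1.10.2]{Ni}. Take $M_2=\langle 2p\rangle\perp Q'$. The coset $\kappa+M_2$ has two shortest vectors, of norm $p/2\geq 5/2$. So $2r(M_2)-s(M_2)\geq-2$.

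If $p\equiv3\bmod4$, let $Q''$ be the lattice with Gram matrix $\left(\begin{smallmatrix}2&1\\1&(p+1)/2\end{smallmatrix}\right)$, and let $u$ be a vector of norm~$2p$. Let $M_2$ be obtained from $D_{10}\perp\ZZ u\perp E_8\perp Q''$ by adjoining $(\mathsf s,u/2)$, whose norm $(5+p)/2$ is even. The coset $\kappa+M_2$ is the union of the classes $(\mathsf c,0)$ and $(\mathsf v,u/2)$, and in the second class all norms are at least~$9/2$. So $s(M_2)=512$ and $r(M_2)\geq180+240$, which gives $2r(M_2)-s(M_2)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B} if $X_0$ is supersingular]
Suppose $B(X)\neq V(X)$.

First assume $\sigma\leq10$. Apply Proposition~\ref{prop:identity} with $d=8$ and $N=N(M)$, for any~$M$ as in Section~\ref{ss:lattices}. Taking the inner product with~$\epsilon$ gives, for almost all $\gamma\in\cG$,
\begin{equation}\label{eq:scalar}
\sum_{m\in P_8(N)}(m\cdot\epsilon)\,w(\gamma m)=2c_8\,w(\gamma\epsilon/3)\, .
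\end{equation}
The group~$\cG$ is transitive on the vectors in~$N_p$ of any given unit norm. The lattice~$L_p$ has a unimodular summand of rank $22-2\sigma\geq2$, so it contains a vector of norm~$2/3$. Therefore $w(\gamma\epsilon/3)>0$ on a non-empty open subset of~$\cG$. It follows from~\eqref{eq:scalar} that $c_8$ is rational, and from Lemma~\ref{lem:w} that
\[
0<\overline w:=\int_\cG w(\gamma\epsilon/3)\,d\gamma<\infty\, .
\]
For $m\in P_8(N)$ the vector $m/2\in N_p$ has norm~$2/3$, and $w(\gamma m)=w(\gamma m/2)$. So the integral of $w(\gamma m)$ is~$\overline w$ as well. We integrate~\eqref{eq:scalar}, divide by~$\overline w$, and use~\eqref{eq:P}. The result is
\[
2r(M)-s(M)=2c_8\, .
\]
The right-hand side does not depend on~$M$. This contradicts Lemma~\ref{lem:two}.

Next assume $\sigma=11$. The lattice $N'=L\cap\eta_{x_0}^{-1}(\Lambda\otimes\hat\ZZ^p)$ is admissible, and $N'_p=L_p$. Its form is divisible by~$p$, and $N'(1/p)$ is even and positive definite of rank~$22$ and determinant~$3$. By Milgram's formula, such lattices form a single genus.

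This genus contains the orthogonal complement~$N_0$ of a root sublattice $A_2\subset A_3$ in the Niemeier lattice with root system~$A_3^8$. Vectors in $N_0^\vee\smallsetminus N_0$ have norm congruent to $4/3$ modulo~$2$. Each one of norm~$4/3$ glues with three shortest vectors of~$A_2^\vee$ to give three roots of the Niemeier lattice. The roots so obtained are exactly those that lie neither in~$A_2$ nor in~$N_0$, and there are six of these. Hence each of the two nonzero classes of $N_0^\vee/N_0$ contains exactly one vector of norm~$4/3$.

The lattice $N=N_0(p)$ is in the genus of~$N'$, so it is admissible. In particular $4p/3\equiv2/3\bmod2$, and we may take $d=4p$. The set $P_2(N)$ is empty and $P_{4p}(N)$ consists of a single vector~$m$. So \eqref{eq:identity} says that $w(\gamma m)=0$ for almost all~$\gamma$. But $\gamma m\in N_p=L_p$, where $w$ is positive. This contradiction completes the proof.
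\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{main1}]
A cubic fourfold is rationally chain connected, so it has a decomposition of the diagonal with rational coefficients. By the argument of Bloch and Srinivas~\cite{BS}, $\CH^2(X_{0,\kbar})_\QQ$ is then a direct summand of $\Pic_\QQ$ of a smooth projective variety over~$\kbar$, compatibly with cycle classes. As $\Pic^0$ is torsion over~$\kbar$, the cycle class map is injective on $\CH^2(X_{0,\kbar})\otimes\QQ_\ell$.

The class~$h^2$ lifts, so it is a boundary. By Theorem~\ref{thm:B}, the boundaries of classes defined over finite extensions of~$K$ therefore span $\CH^2(X_{0,\kbar})_\QQ$. Boundary maps commute with finite push-forward, and taking norms gives surjectivity over~$K$.

The correspondence~$\alpha$ is defined over~$\cO$, so it commutes with~$\partial$. By~\eqref{eq:BD}, $\Pic(F(X_0))_\QQ$ is spanned by $\alpha(\CH^2(X_0))$ and by~$\theta$, which lifts. This gives the assertion for~$F(X)$.
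\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{main2}]
The deduction from~\ref{main1} is standard; compare \cite{Sp} and~\cite{AS}. Write $F=F(X)$ and $F_0=F(X_0)$, and let $q\neq p$ be a prime. By the Merkurjev--Suslin theorem, the $q$-primary torsion $\CH^2(F)\{q\}$ injects into the cokernel of
\[
\CH^2(F,1)\otimes\QQ_q/\ZZ_q\to H^3(F,\QQ_q/\ZZ_q(2))\, .
\]
Purity and proper base change give an exact sequence
\[
H^3(F_0,\QQ_q/\ZZ_q(2))\to H^3(F,\QQ_q/\ZZ_q(2))\to H^2(F_0,\QQ_q/\ZZ_q(1))\, .
\]
By~\ref{main1}, the image of $\CH^2(F,1)\otimes\QQ_q/\ZZ_q$ in the last group is $\Pic(F_0)\otimes\QQ_q/\ZZ_q$, and the quotient by this image is $\Br(F_0)\{q\}$. Hence
\[
\#\CH^2(F)\{q\}\leq\#H^3(F_0,\QQ_q/\ZZ_q(2))\cdot\#\Br(F_0)\{q\}\, .
\]
Both factors are finite, and both equal~$1$ for almost all~$q$. For the first this follows from the Weil conjectures; see \cite[Th\'eor\`eme~2]{CTSS}. For the second it follows from the Tate conjecture for divisors on~$F_0$; see \cite{Cha} and~\cite{Milne}. This proves the assertion about~$\CH^2(F)$.

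Finally, $\beta\alpha$ is multiplication by~$-6$ on one-cycles of degree~$0$ on~$X$, with integral coefficients; compare Shen~\cite{Sh}. Indeed, let $E$ be the exceptional divisor in the blow-up of the diagonal of $X\times X$. The locus of pairs of points on a line in~$X$ has class $(2h_1+h_2-2E)(h_1+2h_2-3E)$, and $\theta$ pulls back to $h_1+h_2-E$. Multiplying this locus by~$\theta^2$ and pushing forward gives $-6\Delta_X$ plus a polynomial in $h_1$ and~$h_2$, and the polynomial acts as zero on one-cycles of degree~$0$. So $6T=\beta\alpha(T)$, and $\alpha(T)$ lies in the finite group just considered.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} A.~Altman and S.~Kleiman, \emph{Foundations of the theory of Fano schemes}, Compositio Math. 34 (1977).

\bibitem{AGHM} F.~Andreatta, E.~Goren, B.~Howard and K.~Madapusi Pera, \emph{Height pairings on orthogonal Shimura varieties}, Compos. Math. 153 (2017).

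\bibitem{AS} M.~Asakura and S.~Saito, \emph{Surfaces over a $p$-adic field with infinite torsion in the Chow group of $0$-cycles}, Algebra Number Theory 1 (2007).

\bibitem{BD} A.~Beauville and R.~Donagi, \emph{La vari\'et\'e des droites d'une hypersurface cubique de dimension~$4$}, C. R. Acad. Sci. Paris 301 (1985).

\bibitem{BS} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem{Chai} C.-L.~Chai, \emph{Monodromy of Hecke-invariant subvarieties}, Pure Appl. Math. Q. 1 (2005).

\bibitem{Cha} F.~Charles, \emph{The Tate conjecture for K3 surfaces over finite fields}, Invent. Math. 194 (2013).

\bibitem{CL} X.~Chen and J.~Lewis, \emph{The Hodge-$\mathcal D$-conjecture for K3 and abelian surfaces}, J. Algebraic Geom. 14 (2005).

\bibitem{CG} C.~H.~Clemens and P.~Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972).

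\bibitem{Col} A.~Collino, \emph{Indecomposable motivic cohomology classes on quartic surfaces and on cubic fourfolds}, in: Algebraic $K$-theory and its applications (Trieste, 1997), World Scientific, 1999.

\bibitem{CTSS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and C.~Soul\'e, \emph{Torsion dans le groupe de Chow de codimension deux}, Duke Math. J. 50 (1983).

\bibitem{De} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem{FM} L.~Fu and B.~Moonen, \emph{The Tate conjecture for even dimensional Gushel--Mukai varieties in characteristic $p\geq5$}, arXiv preprint, 2022.

\bibitem{FuM} J.~Funke and J.~Millson, \emph{Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms}, Amer. J. Math. 128 (2006).

\bibitem{Has} B.~Hassett, \emph{Special cubic fourfolds}, Compositio Math. 120 (2000).

\bibitem{Ka} N.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).

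\bibitem{Ki} M.~Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017).

\bibitem{La} R.~Laza, \emph{The moduli space of cubic fourfolds via the period map}, Ann. of Math. 172 (2010).

\bibitem{Lo} E.~Looijenga, \emph{The period map for cubic fourfolds}, Invent. Math. 177 (2009).

\bibitem{MS} S.~Ma and K.~Sato, \emph{Higher Chow cycles, cyclic cubic fourfolds and Lagrangian subvarieties}, arXiv:2604.02628.

\bibitem{MP1} K.~Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).

\bibitem{MP2} K.~Madapusi Pera, \emph{Integral canonical models for Spin Shimura varieties}, Compos. Math. 152 (2016).

\bibitem{MP3} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{Mar} E.~Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$ type are algebraic}, Compos. Math. 160 (2024).

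\bibitem{Mild} S.~Mildenhall, \emph{Cycles in a product of elliptic curves, and a group analogous to the class group}, Duke Math. J. 67 (1992).

\bibitem{Milne} J.~S.~Milne, \emph{Values of zeta functions of varieties over finite fields}, Amer. J. Math. 108 (1986).

\bibitem{Mur} J.~P.~Murre, \emph{Algebraic equivalence modulo rational equivalence on a cubic threefold}, Compositio Math. 25 (1972).

\bibitem{Ni} V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).

\bibitem{Og} A.~Ogus, \emph{Supersingular K3 crystals}, Ast\'erisque 64 (1979).

\bibitem{RS} A.~Rosenschon and V.~Srinivas, \emph{Algebraic cycles on products of elliptic curves over $p$-adic fields}, Math. Ann. 339 (2007).

\bibitem{Sh} M.~Shen, \emph{On relations among $1$-cycles on cubic hypersurfaces}, J. Algebraic Geom. 23 (2014).

\bibitem{Sp} M.~Spie\ss, \emph{On indecomposable elements of $K_1$ of a product of elliptic curves}, $K$-Theory 17 (1999).

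\bibitem{Sr} R.~Sreekantan, \emph{Higher Chow cycles on an abelian surface and a non-Archimedean analogue of the Hodge-$\mathcal D$-conjecture}, arXiv:1102.1701.

\bibitem{Vo} C.~Voisin, \emph{Th\'eor\`eme de Torelli pour les cubiques de $\PP^5$}, Invent. Math. 86 (1986); erratum, ibid. 172 (2008).

\bibitem{Za} Yu.~Zarhin, \emph{Endomorphisms of abelian varieties over fields of finite characteristic}, Math. USSR Izv. 9 (1975).

\bibitem{Zu} S.~Zucker, \emph{The Hodge conjecture for cubic fourfolds}, Compositio Math. 34 (1977).

\end{thebibliography}

\end{document}
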